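\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,bm,graphicx}
\usepackage[font={small,it}]{caption}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\assume}{\mathrm{SAT}\notin\mathrm{DTIME}(N^{O(\log\log N)})}

\title{Tight Approximation Thresholds for Subspace Approximation,\\ Width, and Quadratic Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
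In $\ell_p$-subspace approximation we are given $n$ points in $\RR^d$, and we seek a $k$-dimensional subspace that minimizes the $\ell_p$ norm of the distances to the points. We determine the best approximation ratio achievable in polynomial time, including its leading constant, for all $2\le p\le\infty$, where $p$ may depend on $n$. The lower bound assumes $\assume$. For $p=\infty$, which covers the center hyperplane problem and the width of a point set, the threshold is $\sqrt{2\ln n}$. The previous hardness factor was $(\log n)^{\delta}$ for an unspecified $\delta>0$. Assuming only $\mathrm P\ne\mathrm{NP}$, we rule out the ratio $(\ln n)^{1/2-\eps}$.

The proof rests on a vector-valued inequality for unsatisfiable constraint systems that multiplies under tensor products. As applications, we show that the threshold for socially fair low-rank approximation with $n$ groups is $2\ln n$, and that Boolean quadratic programming is hard to approximate within $\Omega(\log n)$. The latter matches the semidefinite programming algorithm of Nemirovski, Roos and Terlaky and of Charikar and Wirth up to a constant factor.
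\end{abstract}

\section{Introduction}\label{sec:intro}

Fitting a subspace to a point set is one of the most common ways to summarize data. The least squares fit is easy to compute, but it controls only the average error. When every point, or every group of points, has to be represented well, one needs a loss that gives more weight to large errors.

Let $a_1,\dots,a_n\in\RR^d$ be the columns of a matrix $\bm A$, and let $k<d$. The \emph{$\ell_p$-subspace approximation} problem is
\begin{align}\label{eq:problem}
\opt=\min_{\bm P}\ \|\bm A-\bm P\bm A\|_{2,p},\qquad
\|\bm A-\bm P\bm A\|_{2,p}:=\Big(\sum_{i=1}^n\|a_i-\bm Pa_i\|_2^p\Big)^{1/p},
\end{align}
where $\bm P$ ranges over orthogonal projections of rank $k$. Approximation ratios refer to this norm and not to its $p$th power. The case $p=2$ is principal component analysis. For $p=\infty$ the objective is the largest distance, and if also $k=d-1$ we obtain the \emph{center hyperplane problem}.

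For fixed finite $p$, coresets lead to a $(1+\eps)$-approximation in time exponential in $\poly(k/\eps)$~\cite{CW15}. Bhaskara, Mahabadi, Pittu, Vakilian and Woodruff~\cite{BMPVW25} extended this approach to constrained subspaces, and they appeal to APX-hardness to justify the exponential running time. This raises the question of exactly how much must be lost by an algorithm that runs in polynomial time.

For fixed $2<p<\infty$, the answer for hyperplanes is $\gamma_p:=(\EE|g|^p)^{1/p}$, where $g$ is a standard Gaussian. The algorithm is due to Deshpande, Tulsiani and Vishnoi~\cite{DTV11}, and the matching NP-hardness to Guruswami, Raghavendra, Saket and Wu~\cite{GRSW16}. For $p=\infty$, even the order of magnitude has remained open. Varadarajan, Venkatesh, Ye and Zhang~\cite{VVYZ07} gave an $O(\sqrt{\log n})$-approximation. Strengthening a result of Brieden~\cite{Bri02}, they also ruled out the ratio $(\log n)^\delta$ for some $\delta>0$, unless NP has quasi-polynomial time algorithms. To our knowledge this lower bound has not been improved.

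\subsection{Our Contributions and Applications}

We close this gap, and at the same time handle all values of $p$ between the constants and infinity. Define
\begin{align}\label{eq:Gamma}
\Gamma_p(n):=\inf\big\{\gamma_q\, n^{1/q-1/p}\ :\ 2\le q\le p,\ q<\infty\big\}.
\end{align}
For fixed $p$ this tends to $\gamma_p$ as $n\to\infty$. For $p\to\infty$ it is asymptotic to $\sqrt{p/e}$ when $p\le2\ln n$, and to $n^{-1/p}\sqrt{2\ln n}$ when $p\ge 2\ln n$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\eps>0$, and let $p=p(n)\in[2,\infty]$ be computable in time $\poly(n)$.
\begin{enumerate}
\item[(i)] Assuming $\assume$, no polynomial time algorithm approximates $\ell_p$-subspace approximation within $(1-\eps)\Gamma_p(n)$, even for $k=d-1$.
\item[(ii)] A randomized polynomial time algorithm achieves the ratio $(1+\eps)\Gamma_p(n)$ for every $k$.
\end{enumerate}
In particular, the threshold for $p=\infty$ is $\sqrt{2\ln n}$.
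\end{theorem}

A second reduction gives the optimal exponent of $\ln n$ under the assumption $\mathrm P\ne\mathrm{NP}$.

\begin{theorem}\label{thm:np}
For every $\eps>0$, it is NP-hard to approximate the center hyperplane problem within $(\ln n)^{1/2-\eps}$.
\end{theorem}

\subparagraph*{Overview of Approach.}
For a unit normal $x$, the signed distances from the points to the hyperplane $x^\perp$ form the vector $\bm A^Tx$. These vectors lie in a subspace $W\subseteq\RR^n$. We build $W$ from a formula. If the formula is satisfiable, $W$ contains a $\pm1$ vector. Otherwise every vector of $W$ has norms nearly as large as those of $n$ independent Gaussians with the same variance, all the way up to the maximum norm.

The known route to such a statement divides a vector into blocks, with one coordinate for each label of a constraint system, and takes signed sums within each block. A block that encodes one label gives $\pm1$. A \emph{flat} block, whose mass is spread over many coordinates, gives a nearly Gaussian sum. To see a deviation of $\sqrt{2K}$ standard deviations, the mass must be spread over many more than $K$ coordinates. A tight bound allows only $n=e^{(1+o(1))K}$ points. There are two obstacles. Smooth Label Cover, the usual way to force flatness, needs $N^{\poly(K)}$ blocks. Moreover, using all sign patterns on a block already costs far more than $e^K$ points.

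\emph{Our main idea} is to force flatness by tensoring. We start from a constraint system with a constant alphabet and a small constant gap. We show that if it is unsatisfiable, every solution of the associated linear equations is slightly spread out. This remains true when the entries of the solution are \emph{vectors}, because we can still decode a block by taking its longest entry. The vector-valued statement can be applied to the factors of a tensor power one at a time, and the gains multiply. Hence $O(\log K)$ factors suffice, and there are only $N^{O(\log K)}$ blocks. To remove the second obstacle, we give an explicit family of $e^{(1+o(1))K}$ sign patterns that attains the Gaussian maximum on every flat vector. Taking $K=\Theta(\log N\log\log N)$ completes the reduction.

\paragraph{Relation to Prior Work.}
For fixed $p$, Theorem~\ref{thm:main}(i) follows from~\cite{GRSW16}. The new range is that of unbounded $p$. Encoding the constraints as a subspace and testing it with signed sums also comes from~\cite{GRSW16}; see~\cite{BRS15} for a general formulation. Tensoring is a standard way to amplify hardness for norms~\cite{BGGLT19}. Dinur and Steurer~\cite{DS14} pass to a vector-valued relaxation to obtain multiplicativity in parallel repetition, and analyze it by Cheeger-type rounding; our argument is in the same spirit. Adding an expander to a constraint graph follows Dinur~\cite{Din07}. Hashing with bounded independence is familiar from work on threshold functions~\cite{RS10,MZ13}. Theorem~\ref{thm:main}(ii) refines the algorithms of~\cite{NRT99,VVYZ07,DTV11}. We include it to show that the constant is correct for all $k$ and $p$.

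We do not treat $p<2$, where the problem is much harder. Bhattiprolu~\cite{Bha26} recently proved almost polynomial hardness for subspace distortion, a special case of $p=1$.

\subparagraph*{Applications.}
Table~\ref{table:results} lists three consequences, which we describe next.

\begin{table}[ht]
\centering
\resizebox{\textwidth}{!}{\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|c|}
\hline
\textbf{Problem} & \textbf{Algorithm} & \textbf{Hardness} & \textbf{NP-hardness} & \textbf{Prior Hardness}\\
\hline
Center hyperplane, width (\ref{cor:width}) & $(1+\eps)\sqrt{2\ln n}$ & $(1-\eps)\sqrt{2\ln n}$ & $(\ln n)^{1/2-\eps}$ & $(\log n)^{\delta}$ \cite{VVYZ07}\\
\hline
Socially fair approx.\ (\ref{cor:fair}) & $(2+\eps)\ln n$ & $(2-\eps)\ln n$ & $(\ln n)^{1-\eps}$ & $(\log n)^{2\delta}$ \cite{VVYZ07}\\
\hline
Quadratic programming (\ref{thm:qp}) & $O(\log n)$ \cite{NRT99,CW04} & $\Omega(\log n)$ & $(\ln n)^{1-\eps}$ & $(\log n)^{1-o(1)}$ \cite{MZ24}\\
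\hline
\end{tabular}}
\caption{Here $n$ counts points, groups and variables, respectively. The third column assumes $\assume$. The last column assumes that NP has no quasi-polynomial time algorithms.}\label{table:results}
\end{table}

\subsubsection{Width and Outer Radii}
The \emph{width} of a point set is the least distance between two parallel hyperplanes that enclose it. More generally, an \emph{outer radius} is the minimum, over affine flats of a given dimension, of the largest distance from a point to the flat. Corollary~\ref{cor:width} shows that the threshold for these problems is $\sqrt{2\ln n}$.

\subsubsection{Socially Fair Low-Rank Approximation}
Here the data consist of $n$ groups $\bm A_1,\dots,\bm A_n$, and a rank $k$ projection should minimize $\max_i\|\bm A_i-\bm P\bm A_i\|_F^2$. Song, Vakilian, Woodruff and Zhou~\cite{SVWZ24} studied this problem and showed that constant factor approximation is intractable. Corollary~\ref{cor:fair} shows that its threshold is $2\ln n$.

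\subsubsection{Boolean Quadratic Programming}
Given a symmetric matrix $\bm Q$ with zero diagonal, the task is to maximize $\xi^T\bm Q\xi$ over $\xi\in\{\pm1\}^n$. Semidefinite programming gives an $O(\log n)$-approximation~\cite{NRT99,CW04}. Arora, Berger, Hazan, Kindler and Safra~\cite{ABHKS05} proved hardness within a small power of $\log n$. Khot and Safra~\cite{KS13} raised the exponent to $1/6-o(1)$, and Minzer and Zheng~\cite{MZ24} to $1-o(1)$. Both improvements construct new PCPs, and all three reductions take quasi-polynomial time. Theorem~\ref{thm:qp} gives the tight bound $\Omega(\log n)$ from the basic PCP theorem. It also gives NP-hardness within $(\ln n)^{1-\eps}$.

\section{Preliminaries}\label{sec:prelims}

We write $\|x\|_p$ for the usual $\ell_p$ norm. For a random variable $S$, we write $\|S\|_{L_p}=(\EE|S|^p)^{1/p}$. For $f\in\RR^n$, the norm $\|f\|_{L_p}$ refers to a uniformly random coordinate, and $\|f\|_{L_2(\mu)}$ to a coordinate drawn from $\mu$. We use the convention $1/\infty=0$. The letter $N$ always denotes the size of a SAT instance, which we assume is large in terms of $\eps$.

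The function $q\mapsto\gamma_q$ is continuous and increasing, with $\gamma_2=1$ and $\gamma_q\sim\sqrt{q/e}$ as $q\to\infty$. Independent standard Gaussians satisfy $\EE\max_{j\le n}g_j\sim\sqrt{2\ln n}$. This expectation is at most $\gamma_qn^{1/q}$ for every $q\ge2$. Together with the choice $q=2\ln n$ in~\eqref{eq:Gamma}, this shows that $\Gamma_\infty(n)\sim\sqrt{2\ln n}$.

For $K\ge1$ and $p\in[2,\infty]$, set
\begin{align}\label{eq:G}
G_p(K):=\gamma_q\,e^{K(1/q-1/p)},\qquad\text{where } q=\min\{p,2K\}.
\end{align}
Since $0\le K(1/q-1/p)\le1/2$, using this $q$ in~\eqref{eq:Gamma} gives
\begin{align}\label{eq:compare}
\Gamma_p(n)\le e^{\eta/2}\,G_p(K)\qquad\text{whenever }\ln n\le(1+\eta)K.
\end{align}

We use the following known results.

\begin{theorem}[PCP theorem with bounded occurrences~\cite{ALMSS98,Fei98}]\label{thm:pcp}
There are a constant $c_0\in(0,1)$ and a polynomial time reduction from SAT to 3CNF formulas in which each clause has three distinct variables and each variable occurs in at most five clauses, with the following property. Satisfiable instances map to satisfiable formulas. Unsatisfiable instances map to formulas in which every assignment falsifies at least a $c_0$ fraction of the clauses.
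\end{theorem}

\begin{lemma}[Expanders; see~\cite{Din07}]\label{lem:expander}
There are constants $d_0,h_0>0$ such that, on any vertex set $V$, one can construct in polynomial time a $d_0$-regular multigraph in which at least $h_0\min\{|U|,|V\setminus U|\}$ edges leave each set $U\subseteq V$.
\end{lemma}

\begin{lemma}[Khintchine's inequality~\cite{Haa81}]\label{lem:khintchine}
For $q\ge2$, real numbers $c_j$ and independent uniform signs $\xi_j$, we have $\|\sum_j\xi_jc_j\|_{L_q}\le\gamma_q\|c\|_2$.
\end{lemma}

\begin{lemma}[Schur--Horn~\cite{Hor54,CL83}]\label{lem:horn}
If $\lambda_1,\dots,\lambda_d\in[0,1]$ sum to an integer $m$, there is an orthogonal projection of rank $m$ with diagonal $(\lambda_1,\dots,\lambda_d)$. It can be constructed with at most $d-1$ plane rotations.
\end{lemma}

\subparagraph*{Remark on the Complexity Assumptions.}
The assumption $\assume$ is that of Feige's threshold for set cover~\cite{Fei98}, and also that of the hardness theorem in~\cite{BMPVW25}. All our reductions are deterministic. They rule out randomized algorithms under the corresponding randomized assumptions. The reduction behind Theorem~\ref{thm:np} has polynomial size. Thus, under the Exponential Time Hypothesis, even the ratio $(\ln n)^{1/2-\eps}$ requires time exponential in a power of $k$.

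\section{Framework for Hardness of Subspace Approximation}\label{sec:framework}

We turn a SAT instance into a subspace of $\RR^n$ in three steps.

\begin{enumerate}
\item \textbf{Encode:} We construct a set $V$ of size $\poly(N)$, an alphabet $\Sigma$ of size $7$, and a rational subspace $X\subseteq\RR^{V\times\Sigma}$ (Definition~\ref{def:X}). A vector $y\in X$ consists of \emph{blocks} $y_v\in\RR^\Sigma$. If the instance is satisfiable, $X$ contains a vector all of whose blocks are standard basis vectors.

\item \textbf{Tensor:} A vector $x\in X^{\otimes M}$ consists of blocks $x_\bv\in\RR^{\Sigma^M}$, indexed by $\bv\in V^M$. For each $r\in(2,4]$ there is a constant $\theta\in(0,1)$ such that, if the instance is unsatisfiable, then
\begin{align}\label{eq:tensor}
\sum_{\bv}\|x_\bv\|_r^r\le\theta^M\sum_{\bv}\|x_\bv\|_2^r\qquad\text{for all $M\ge1$ and } x\in X^{\otimes M}.
\end{align}
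This is Lemma~\ref{lem:tensor}.

\item \textbf{Test:} For each $\eta\in(0,1)$ there are constants $B\ge9$, $D\ge2$ and $\tau\in(0,1)$ with the following property. Given an integer $R\ge1$ and a power of two $T$, we can construct a multiset $Z\subseteq\{\pm1\}^R$, in time polynomial in its size, with
\begin{align}\label{eq:size}
B^T\le|Z|\le B^T\,(2^{B+1}RT)^D.
\end{align}
For $z$ uniform in $Z$, every $w\in\RR^R$ satisfies
\begin{align}\label{eq:isotropy}
\|\langle z,w\rangle\|_{L_2}=\|w\|_2.
\end{align}
Call $w$ \emph{flat} if $\|w\|_\infty^2\le(\tau/T)\|w\|_2^2$. Every flat $w$ also satisfies
\begin{align}\label{eq:flat}
\|\langle z,w\rangle\|_{L_p}\ge(1-\eta)\,G_p(T\ln B)\,\|w\|_2\qquad\text{for all }p\in[2,\infty].
\end{align}
This is Lemma~\ref{lem:signs}.
\end{enumerate}

We first combine the three steps into one statement, and then justify each of them.

\begin{theorem}\label{thm:framework}
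For every $\eps\in(0,1)$ there is a deterministic algorithm that, given a SAT instance of size $N$, runs in time $N^{O(\log\log N)}$ and outputs a rational basis of a subspace $W\subseteq\RR^n$, where $n\ge N$, such that:
\begin{enumerate}
\item If the instance is satisfiable, then $W$ contains a vector in $\{\pm1\}^n$.
\item Otherwise, $\|f\|_{L_p}\ge(1-\eps)\,\Gamma_p(n)\,\|f\|_{L_2}$ for all $f\in W$ and all $p\in[2,\infty]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\eta=\eps/3$, and fix $r\in(2,4]$ with $\gamma_r\le1+\eta$. These determine $\theta,B,D,\tau$. Let $T$ be the least power of two that is at least $C\ln N\ln\ln N$, for a constant $C$ chosen below. Let $M$ be the least integer with $\theta^M\le\eta(\tau/T)^2$, so that $M=O(\log T)$. Take $Z$ from the third step with $R=7^M$, and put $K=T\ln B$ and $n=|V|^M|Z|$. To each $x\in X^{\otimes M}$ associate the vector
\[
f(\bv,z)=\langle z,x_\bv\rangle,\qquad \bv\in V^M,\ z\in Z,
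\]
and let $W\subseteq\RR^n$ be the space of these vectors.

By~\eqref{eq:size}, $K\le\ln n\le K+O(\log T\log N)$, where the implied constant does not depend on $C$. For large $N$ we have $\ln T\le2\ln\ln N$. A large enough $C$ therefore ensures $\ln n\le(1+\eta)K$. Thus $N\le n\le N^{O(\log\log N)}$. A basis of $W$ is obtained in time $\poly(n)$ from the tensor products of basis vectors of $X$.

If the instance is satisfiable, let $y\in X$ be the vector from the first step. Every block of $y^{\otimes M}$ is a standard basis vector, so the associated $f$ has entries $\pm1$.

Suppose that the instance is unsatisfiable. For $p\le r$ the claim holds because $\|f\|_{L_p}\ge\|f\|_{L_2}$ and $\Gamma_p(n)\le\gamma_p\le1+\eta$. So let $p>r$, and put $s_\bv=\|x_\bv\|_2$. By~\eqref{eq:isotropy}, $\|f\|_{L_2}=\|s\|_{L_2}$. Let $F$ be the set of $\bv$ for which $x_\bv$ is flat. For $\bv\notin F$ we have $\|x_\bv\|_r^r\ge\|x_\bv\|_\infty^r\ge(\tau/T)^2s_\bv^r$. Hence~\eqref{eq:tensor} gives
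\[
\sum_{\bv\notin F}s_\bv^r\le(T/\tau)^2\,\theta^M\sum_\bv s_\bv^r\le\eta\sum_\bv s_\bv^r.
\]
It follows that
\[
\|s\mathbf 1_F\|_{L_p}\ge\|s\mathbf 1_F\|_{L_r}\ge(1-\eta)\|s\|_{L_r}\ge(1-\eta)\|f\|_{L_2}.
\]
Now apply~\eqref{eq:flat} to each block in $F$, and then use~\eqref{eq:compare}:
\[
\|f\|_{L_p}\ge(1-\eta)\,G_p(K)\,\|s\mathbf 1_F\|_{L_p}\ge(1-\eta)^2e^{-\eta/2}\,\Gamma_p(n)\,\|f\|_{L_2}.
\]
Finally, $(1-\eta)^2e^{-\eta/2}\ge1-3\eta=1-\eps$.
\end{proof}

We now define the subspace used in the first step.

\begin{defn}[The constraint graph and its subspace]\label{def:X}
Apply Theorem~\ref{thm:pcp}, and let $V$ be the set of clauses. Identify $\Sigma$ with the seven satisfying assignments of each clause. We form a multigraph on $V$ in which each edge $e=uv$ carries two maps $\pi_{e,u},\pi_{e,v}:\Sigma\to\{0,1\}$.
\begin{itemize}
\item For each variable and each pair of clauses containing it, add an edge whose maps return the value of that variable.
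\item Add the edges of the expander from Lemma~\ref{lem:expander}, omitting loops, with both maps identically zero.
\end{itemize}
The degrees are at most $\Delta:=12+d_0$. A labeling $(\sigma_v)_{v\in V}$ \emph{satisfies} $e=uv$ if $\pi_{e,u}(\sigma_u)=\pi_{e,v}(\sigma_v)$, and \emph{violates} it otherwise. The subspace $X$ consists of all $y\in\RR^{V\times\Sigma}$ such that
\begin{align}\label{eq:X}
\sum_{\sigma:\,\pi_{e,u}(\sigma)=b}y_{u,\sigma}=\sum_{\sigma:\,\pi_{e,v}(\sigma)=b}y_{v,\sigma}\qquad\text{for all edges $e=uv$ and } b\in\{0,1\}.
\end{align}
\end{defn}

A satisfying assignment gives a labeling that satisfies all edges. Its indicator vector lies in $X$, as required. In the unsatisfiable case we need a bound that applies to every subset of the vertices.

\begin{lemma}\label{lem:bad}
There is a constant $\alpha>0$ such that the following holds for unsatisfiable instances. Fix a labeling and a set $U\subseteq V$. Call an edge \emph{bad} if it has exactly one endpoint in $U$, or if it has both endpoints in $U$ and is violated. Then there are at least $\alpha|U|$ bad edges.
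\end{lemma}

\begin{proof}
Give each variable the value it has in the label of one clause containing it. This assignment satisfies every clause that meets no violated edge. Hence at least $c_0|V|/2$ edges are violated.

Let $c_1=c_0/(4\Delta)$. If $|V\setminus U|\ge c_1|V|$, then at least $h_0c_1|U|$ expander edges leave $U$. Otherwise at most $c_0|V|/4$ edges meet $V\setminus U$, so at least $c_0|V|/4$ violated edges lie inside $U$. Take $\alpha=\min\{h_0c_1,c_0/4\}$.
\end{proof}

The next lemma is the key step. Its constant does not depend on the dimension of $H$.

\begin{lemma}[Vector-valued soundness]\label{lem:vector}
For each $r\in(2,4]$ there is a constant $\theta\in(0,1)$ such that the following holds for unsatisfiable instances. If vectors $y_{v,\sigma}$ in a Euclidean space $H$ satisfy~\eqref{eq:X}, then
\begin{align}\label{eq:vector}
\sum_{v\in V}\sum_{\sigma\in\Sigma}\|y_{v,\sigma}\|_2^r\le\theta\sum_{v\in V}\Big(\sum_{\sigma\in\Sigma}\|y_{v,\sigma}\|_2^2\Big)^{r/2}.
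\end{align}
\end{lemma}

\begin{proof}
Give $v$ a label $\sigma_v$ that maximizes $\|y_{v,\sigma}\|_2$. Define the head, tail and total norms
\[
h_v=\|y_{v,\sigma_v}\|_2,\qquad t_v=\Big(\sum_{\sigma\ne\sigma_v}\|y_{v,\sigma}\|_2^2\Big)^{1/2},\qquad s_v=(h_v^2+t_v^2)^{1/2}.
\]
We first show that the tails carry a constant share of the total.

By Cauchy--Schwarz, the sum of any subset of the six vectors $y_{v,\sigma}$ with $\sigma\ne\sigma_v$ has norm at most $3t_v$. Consider an edge $e=uv$, and let $m_e=\max\{h_u,h_v\}$. If $e$ is satisfied, then~\eqref{eq:X} with $b=\pi_{e,u}(\sigma_u)$ has one head vector on each side, so
\[
|h_u-h_v|\le3(t_u+t_v).
\]
If $e$ is violated, each head vector appears in an equation that does not contain the other, so
\[
m_e\le3(t_u+t_v).
\]

For $\lambda\ge0$ let $U_\lambda=\{v:h_v^r>\lambda\}$. A satisfied edge is bad for $U_\lambda$ on a set of $\lambda$ of length $|h_u^r-h_v^r|\le4m_e^{r-1}|h_u-h_v|$. A violated edge is bad on a set of length $m_e^r$. In both cases the length is at most $12m_e^{r-1}(t_u+t_v)$. Integrating Lemma~\ref{lem:bad} over $\lambda$ and applying H\"older's inequality, we get
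\begin{align*}
\alpha\|h\|_r^r&\le12\sum_{e=uv}m_e^{r-1}(t_u+t_v)\\
&\le12\Big(\sum_em_e^r\Big)^{\frac{r-1}{r}}\Big(\sum_{e=uv}(t_u+t_v)^r\Big)^{\frac1r}
\le24\Delta\,\|h\|_r^{r-1}\|t\|_r.
\end{align*}
The last step uses $\sum_em_e^r\le\Delta\|h\|_r^r$ and $\sum_{e}(t_u+t_v)^r\le2^r\Delta\|t\|_r^r$. Therefore
\begin{align}\label{eq:tails}
\|s\|_r\le\|h\|_r+\|t\|_r\le C_1\|t\|_r,\qquad C_1:=1+24\Delta/\alpha.
\end{align}

Let $\kappa=(r-2)/2\in(0,1]$. For $s_v>0$, the inequality $(1-a)^\kappa\le1-\kappa a$ on $[0,1]$ gives
\[
\sum_\sigma\|y_{v,\sigma}\|_2^r\le h_v^{r-2}s_v^2=s_v^r\,(1-t_v^2/s_v^2)^\kappa\le s_v^r-\kappa s_v^{r-2}t_v^2\le s_v^r-\kappa t_v^r.
\]
The resulting bound is trivial when $s_v=0$. Summing over $v$ and using~\eqref{eq:tails} proves~\eqref{eq:vector} with $\theta=1-\kappa C_1^{-r}$.
\end{proof}

\begin{lemma}[Tensorization]\label{lem:tensor}
For unsatisfiable instances, inequality~\eqref{eq:tensor} holds with the constant $\theta$ of Lemma~\ref{lem:vector}.
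\end{lemma}

\begin{proof}
For $0\le j\le M$ let
\[
\Phi_j=\sum_{\bv\in V^M}\ \sum_{\sigma_1,\dots,\sigma_j}\Big(\sum_{\sigma_{j+1},\dots,\sigma_M}x_{\bv,(\sigma_1,\dots,\sigma_M)}^2\Big)^{r/2}.
\]
Then $\Phi_0=\sum_\bv\|x_\bv\|_2^r$ and $\Phi_M=\sum_\bv\|x_\bv\|_r^r$. It suffices to prove $\Phi_j\le\theta\Phi_{j-1}$ for $1\le j\le M$.

Fix the vertices $v_i$ for $i\ne j$ and the labels $\sigma_i$ for $i<j$. For each pair $(v_j,\sigma_j)$, collect the entries of $x$ over all choices of $\sigma_{j+1},\dots,\sigma_M$ into a vector $y_{v_j,\sigma_j}\in\RR^{\Sigma^{M-j}}$. Since $x\in X^{\otimes M}$, fixing all indices other than $(v_j,\sigma_j)$ leaves an element of $X$. So these vectors satisfy~\eqref{eq:X} in each coordinate, and Lemma~\ref{lem:vector} applies to them. Sum~\eqref{eq:vector} over all choices of the fixed indices. The left sides add up to $\Phi_j$ and the right sides to $\theta\Phi_{j-1}$.
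\end{proof}

It remains to construct $Z$. We need a central limit theorem only in a constant dimension. Write $E_m=\EE\max_{j\le m}g_j$ for independent standard Gaussians $g_j$.

\begin{lemma}\label{lem:clt}
For every integer $B\ge9$ and $\eta'\in(0,1)$ there are $D\ge2$ and $\tau\in(0,1)$ such that the following holds for all $R$ and all $\rho\in(0,1]$. Let $U_1,\dots,U_R$ be $D$-wise independent random vectors, each uniform in $\{\pm1\}^B$ with probability $\rho$ and zero otherwise. Let $\|w\|_2=1$ and $\|w\|_\infty^2\le\tau\rho$. Then $Y=(Y_0,\dots,Y_{B-1})=\rho^{-1/2}\sum_iw_iU_i$ satisfies
\[
\|Y_0\|_{L_p}\ge(1-\eta')\gamma_p\quad(2\le p\le\ln B),\qquad
\EE\max_{0\le c<B'}Y_c\ge(1-\eta')E_{B'}\quad(2\le B'\le B).
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $D\to\infty$ and $\tau\to0$. The mixed moments of $Y$ of order at most $D$ are the same as for fully independent $U_i$. In the fully independent case, $Y$ has mean zero and identity covariance. Every mixed moment of $U_i$ of positive order has absolute value at most $\rho$, so its joint cumulants of order $m$ are $O_m(\rho)$. Cumulants add over independent summands. Hence, for $m\ge3$, the joint cumulants of $Y$ of order $m$ are bounded in absolute value by
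\[
O_m(\rho)\cdot\rho^{-m/2}\sum_i|w_i|^m=O_m\big(\tau^{(m-2)/2}\big).
\]
So along the sequence, all moments of $Y$ converge to those of a standard Gaussian vector in $\RR^B$. By the method of moments, $Y$ converges to this vector in distribution. By uniform integrability, the expectations of continuous functions of polynomial growth converge too.

Thus $\EE\max_{c<B'}Y_c\to E_{B'}>0$ for each of the finitely many $B'$, and $\|Y_0\|_{L_p}\to\gamma_p$ for each $p$. The latter convergence is uniform on $[2,\ln B]$, since the functions are monotone in $p$ and the limit is continuous. This contradicts the choice of the sequence.
\end{proof}

\begin{lemma}[A small family of sign patterns]\label{lem:signs}
For each $\eta\in(0,1)$ there are constants $B,D,\tau$ such that, for every $R\ge1$ and every power of two $T$, a multiset $Z\subseteq\{\pm1\}^R$ satisfying~\eqref{eq:size}, \eqref{eq:isotropy} and~\eqref{eq:flat} can be constructed in time polynomial in its size.
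\end{lemma}

\begin{proof}
Let $\eta'=\eta/3$. Choose a perfect square $B\ge9$ so large that
\begin{align}\label{eq:B}
E_{B'}\ge(1-\eta')\sqrt{2\ln(B'+1)}\ \text{ for }B'\ge\sqrt B,\qquad
\sqrt{q/e}\ge(1-\eta')\gamma_q\ \text{ for }q\ge\ln B.
\end{align}
Take $D$ and $\tau$ from Lemma~\ref{lem:clt}.

\emph{Construction.} A \emph{seed} assigns to each coordinate $i\in[R]$ a bucket $b(i)\in[T]$ and a sign vector $\xi_i\in\{\pm1\}^{\ZZ_B}$. For a random seed, the pairs $(b(i),\xi_i)$ should be uniform and $D$-wise independent. To obtain this, evaluate a random polynomial of degree less than $D$ at $R$ distinct points of the smallest field of characteristic two with at least $2^BRT$ elements, and keep $B+\log_2T$ bits of each value. There are at most $(2^{B+1}RT)^D$ seeds.

For each seed and each $j=(j_1,\dots,j_T)\in\ZZ_B^T$, put into $Z$ the vector $z(j)$ with entries
\[
z(j)_i=\xi_i(j_{b(i)}).
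\]
In words, each bucket chooses one of $B$ sign patterns. This gives~\eqref{eq:size}. For fixed $j$ and a random seed, the entries of $z(j)$ are pairwise independent uniform signs, which gives~\eqref{eq:isotropy}.

\emph{Grouping the buckets.} Let $w$ be a flat unit vector. Choose the seed and $j$ uniformly and independently, and let $S=\langle z(j),w\rangle$. For a power of two $T'\le T$, split $[T]$ into equal groups $I_1,\dots,I_{T'}$, and define
\[
Y^{(\ell)}_c=\sqrt{T'}\sum_{i:\,b(i)\in I_\ell}w_i\,\xi_i(j_{b(i)}+c),\qquad \ell\in[T'],\ c\in\ZZ_B.
\]
Conditioned on $j$, each vector $Y^{(\ell)}$ satisfies the hypotheses of Lemma~\ref{lem:clt} with $\rho=1/T'$.

If $p\le\ln B$, take $T'=1$. Then $S=Y^{(1)}_0$ and $G_p(T\ln B)=\gamma_p$, so~\eqref{eq:flat} follows from Lemma~\ref{lem:clt}.

\emph{Large $p$.} Suppose $p>\ln B$. Put $K=T\ln B$ and $q=\min\{p,2K\}$. Since $\ln B\le q\le2T\ln B$, we can choose the power of two $T'\le T$ with $T'\ln B\le q\le2T'\ln B$. Then $B':=\lfloor e^{q/(2T')}\rfloor$ lies between $\sqrt B$ and $B$. For $\mathbf c\in\{0,\dots,B'-1\}^{T'}$ let
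\[
S_{\mathbf c}=\frac1{\sqrt{T'}}\sum_{\ell=1}^{T'}Y^{(\ell)}_{c_\ell}.
\]
This equals $\langle z(j'),w\rangle$, where $j'$ is obtained from $j$ by adding $c_\ell$ to the entries in $I_\ell$. So for each fixed $\mathbf c$, the variable $S_{\mathbf c}$ has the same distribution as $S$. There are at most $e^{q/2}$ choices of $\mathbf c$, and therefore
\[
\EE\max_{\mathbf c}S_{\mathbf c}\le e^{q/(2p)}\,\|S\|_{L_p}.
\]
On the other hand, the maximum can be taken separately in each group. By Lemma~\ref{lem:clt} and~\eqref{eq:B},
\[
\EE\max_{\mathbf c}S_{\mathbf c}\ge(1-\eta')\sqrt{T'}\,E_{B'}\ge(1-\eta')^2\sqrt{2T'\ln(B'+1)}\ge(1-\eta')^2\sqrt q.
\]
Combining the two bounds and using~\eqref{eq:B} again,
\[
\|S\|_{L_p}\ge(1-\eta')^2\sqrt{q/e}\ e^{\frac q2(\frac1q-\frac1p)}\ge(1-\eta)\,\gamma_q\,e^{\frac q2(\frac1q-\frac1p)}.
\]
Either $q=p$ or $q=2K$. In both cases the exponent equals $K(1/q-1/p)$, so the right side is $(1-\eta)G_p(K)$.
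\end{proof}

\section{Applications}\label{sec:applications}

The following definition lets us treat the output of Theorem~\ref{thm:framework} and the output of the reduction in Section~\ref{sec:np} together.

\begin{defn}\label{def:weighted}
A \emph{weighted subspace} $(W,\mu)$ consists of a rational subspace $W\subseteq\RR^n$ and a rational probability distribution $\mu$ on $[n]$ such that $\|\cdot\|_{L_2(\mu)}$ is a norm on $W$. It is a \emph{YES instance} if some $f\in W$ has $\|f\|_\infty\le1$ and $\|f\|_{L_2(\mu)}=1$. It is a \emph{$(p,L)$-NO instance} if $\|f\|_{L_p}\ge L\|f\|_{L_2(\mu)}$ for all $f\in W$.
\end{defn}

Theorem~\ref{thm:framework} produces such instances with $\mu$ uniform and $L=(1-\eps)\Gamma_p(n)$. Theorem~\ref{thm:np-gap} below produces them in polynomial time with $p=\infty$ and $L=(\ln n)^{1/2-\eps}$. We may assume $W\ne\{0\}$, since otherwise the formula is known to be unsatisfiable.

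\subsection{$\ell_p$-Subspace Approximation}

\subsubsection{The Lower Bound}

\begin{lemma}\label{lem:points}
Fix $\eta>0$. From a weighted subspace we can compute in polynomial time an instance of~\eqref{eq:problem} with $n$ rational points and $k=d-1$. YES instances give $\opt\le(1+\eta)n^{1/p}$, and $(p,L)$-NO instances give $\opt\ge Ln^{1/p}$.
\end{lemma}

\begin{proof}
Let $d=\dim W$. Gram--Schmidt without normalization gives a rational basis of $W$ that is orthogonal in $L_2(\mu)$. Scale each basis vector by a rational number so that its $L_2(\mu)$ norm lies in $[1,1+\eta]$. Let these vectors be the rows of $\bm A$. Then
\[
\|x\|_2\le\|\bm A^Tx\|_{L_2(\mu)}\le(1+\eta)\|x\|_2\qquad\text{for all }x\in\RR^d.
\]
The hyperplane $x^\perp$ has cost $n^{1/p}\|\bm A^Tx\|_{L_p}/\|x\|_2$. In a NO instance this is always at least $Ln^{1/p}$. In a YES instance, write the promised vector as $f=\bm A^Tx$. Then $\|f\|_{L_p}\le1$ and $\|x\|_2\ge1/(1+\eta)$.
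\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
We may assume $\eps<1$. Apply Theorem~\ref{thm:framework} with $\eps/3$ in place of $\eps$, and then Lemma~\ref{lem:points} with $\eta=\eps/3$. On a satisfiable formula, an algorithm with ratio $(1-\eps)\Gamma_p(n)$ finds a solution of cost at most $(1-2\eps/3)\Gamma_p(n)n^{1/p}$. On an unsatisfiable formula, every solution costs at least $(1-\eps/3)\Gamma_p(n)n^{1/p}$. Such an algorithm would decide SAT in time $N^{O(\log\log N)}$.
\end{proof}

The same bound holds in larger codimension. Pad the points with zero coordinates and keep $k$ unchanged. Every $k$-dimensional subspace is orthogonal to some unit vector $x$ in the original $\RR^{k+1}$. Its distance to $a_i$ is then at least $|\langle a_i,x\rangle|$, so the optimum does not change. The bound also holds for the partition-constrained problem of~\cite{BMPVW25}, which contains~\eqref{eq:problem}.

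\subsubsection{A Matching Algorithm}

We state the algorithm for groups of points. Theorem~\ref{thm:main}(ii) is the case in which each group is one point.

\begin{theorem}\label{thm:algorithm}
Let $\bm A_1,\dots,\bm A_n$ be rational matrices with $d$ rows, let $k<d$, and let $p\in[2,\infty]$. For every fixed $\eps>0$, a randomized polynomial time algorithm finds, with probability at least $2/3$, a rank $k$ projection $\bm P$ that minimizes $\big\|(\|\bm A_i-\bm P\bm A_i\|_F)_{i\le n}\big\|_p$ to within a factor $(1+\eps)\Gamma_p(n)$.
\end{theorem}

\begin{proof}
For $\bm Q\succeq0$ put $\rho_i=\tr(\bm A_i^T\bm Q\bm A_i)^{1/2}$, and solve
\[
\min\ \|\rho\|_p^2\qquad\text{subject to}\qquad 0\preceq\bm Q\preceq\bm I,\quad\tr\bm Q=d-k.
\]
The objective is the $\ell_{p/2}$ norm of a linear function of $\bm Q$, so the program is convex. The matrices $\bm I-\bm P$ are feasible, so $\|\rho\|_p\le\opt$.

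Write $\bm Q=\bm U\operatorname{diag}(\lambda)\bm U^T$, where $\bm U$ is orthogonal with columns $u_j$. Lemma~\ref{lem:horn} gives a projection $\bm\Pi$ of rank $d-k$ with diagonal $\lambda$. Let $\bm D$ be diagonal with independent uniform signs $\xi_j$. We output the rank $k$ projection
\[
\bm P=\bm I-\bm U\bm D\bm\Pi\bm D\bm U^T.
\]

Fix $i$ and a finite $q\in[2,p]$, and put $\bm C_j=(\bm\Pi e_j)(u_j^T\bm A_i)$. Then $\|\bm A_i-\bm P\bm A_i\|_F=\|\sum_j\xi_j\bm C_j\|_F$. Since $\|\bm\Pi e_j\|_2^2=\lambda_j$, we also have $\sum_j\|\bm C_j\|_F^2=\rho_i^2$. Let $\bm G$ be an independent standard Gaussian matrix. Lemma~\ref{lem:khintchine} and the triangle inequality in $L_{q/2}$ give
\[
\EE\Big\|\sum_j\xi_j\bm C_j\Big\|_F^q=\gamma_q^{-q}\,\EE\Big|\sum_j\xi_j\langle\bm G,\bm C_j\rangle\Big|^q\le\EE\Big(\sum_j\langle\bm G,\bm C_j\rangle^2\Big)^{q/2}\le\gamma_q^q\rho_i^q.
\]
So we can write $\|\bm A_i-\bm P\bm A_i\|_F=\rho_i\zeta_i$ with $\zeta_i\ge0$ and $\EE\zeta_i^q\le\gamma_q^q$. If $\rho=0$ we are done. Otherwise let $\Lambda$ be the cost of $\bm P$ divided by $\|\rho\|_p$. For finite $p$, set $\omega_i=\rho_i^p/\|\rho\|_p^p$. Using $\max_i\zeta_i^q\le\sum_i\zeta_i^q$, we get
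\[
\Lambda^q=\Big(\sum_i\omega_i\zeta_i^p\Big)^{q/p}\le\Big(\sum_i\omega_i\zeta_i^q\Big)^{q/p}\Big(\sum_i\zeta_i^q\Big)^{1-q/p}.
\]
H\"older's inequality now gives $\EE\Lambda^q\le\gamma_q^qn^{1-q/p}$. For $p=\infty$ the same bound follows from $\Lambda^q\le\sum_i\zeta_i^q$. Optimizing over $q$ yields $\EE\Lambda\le\Gamma_p(n)$. By Markov's inequality, it suffices to take the best of $O(1/\eps)$ independent roundings.

The convex program and the matrix decompositions can be computed to inverse exponential accuracy in polynomial time. This accuracy suffices. If $[\bm A_1\cdots\bm A_n]$ has rank at most $k$, we solve the problem exactly by linear algebra. Otherwise its $(k+1)$st singular value, and hence $\opt$, is at least inverse exponential in a polynomial of the input length.
\end{proof}

\subsection{Width and Outer Radii}

\begin{cor}\label{cor:width}
For every $\eps>0$ and large $n$, the width and all outer radii of $n$ points can be approximated within $(1+\eps)\sqrt{2\ln n}$ in randomized polynomial time. Assuming $\assume$, the width cannot be approximated within $(1-\eps)\sqrt{2\ln n}$ in polynomial time. Approximating it within $(\ln n)^{1/2-\eps}$ is NP-hard.
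\end{cor}

\begin{proof}
The width of $\{\pm a_1,\dots,\pm a_n\}$ is twice the optimum of the center hyperplane problem. So the lower bounds follow from Lemma~\ref{lem:points} and Theorems~\ref{thm:framework} and~\ref{thm:np-gap}.

For the algorithm we must allow a translation. In the program of Theorem~\ref{thm:algorithm}, add variables $b\in\RR^d$ and $t\in\RR$, and use
\[
\rho_i^2=a_i^T\bm Qa_i-2b^Ta_i+t,\qquad\begin{pmatrix}\bm Q&b\\b^T&t\end{pmatrix}\succeq0.
\]
A flat through a point $c$ gives a feasible solution of the same cost, with $\bm Q=\bm I-\bm P$, $b=\bm Qc$ and $t=c^T\bm Qc$. Conversely, every feasible solution has $b=\bm Qc$ and $t\ge c^T\bm Qc$ for some $c$. Then $\rho_i^2\ge(a_i-c)^T\bm Q(a_i-c)$, and we apply the rounding to the points $a_i-c$.
\end{proof}

\subsection{Socially Fair Low-Rank Approximation}

\begin{cor}\label{cor:fair}
For every $\eps>0$ and large $n$, the problem $\min_{\bm P}\max_{i\le n}\|\bm A_i-\bm P\bm A_i\|_F^2$ has a randomized polynomial time $(2+\eps)\ln n$-approximation. Assuming $\assume$, it has no polynomial time $(2-\eps)\ln n$-approximation. Approximating it within $(\ln n)^{1-\eps}$ is NP-hard.
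\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:algorithm} with $p=\infty$ and square the guarantee. For the lower bounds, let each group be a single point and use Theorems~\ref{thm:main}(i) and~\ref{thm:np}.
\end{proof}

\subsection{Boolean Quadratic Programming}

A quadratic penalty can enforce membership in $W$. The penalty creates diagonal entries, and duplicating the variables makes their contribution negligible.

\begin{lemma}\label{lem:qp}
Let $n\ge4$ and $1\le L\le\sqrt n$. From a weighted subspace of $\RR^n$ we can compute in polynomial time a Boolean quadratic program with zero diagonal and $8n^3$ variables. Its optimum is at least $3/4$ for YES instances and at most $3/L^2$ for $(\infty,L)$-NO instances.
\end{lemma}

\begin{proof}
Let $\bm\Pi$ be the orthogonal projection onto $W^\perp$ in the standard inner product. This is a rational matrix. Put $\bm Q=\operatorname{diag}(\mu)-8\bm\Pi$, and consider $y^T\bm Qy$ for $y\in[-1,1]^n$. In a YES instance, the promised vector $f$ has $f^T\bm Qf=1$.

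In a NO instance, write $y=f+h$ with $f\in W$ and $h=\bm\Pi y$. We have $\|h\|_{L_2(\mu)}\le\|h\|_\infty\le\|h\|_2$ and $\|f\|_\infty\le1+\|h\|_2$. Thus
\[
\|y\|_{L_2(\mu)}\le\frac{1+\|h\|_2}{L}+\|h\|_2\le\frac1L+2\|h\|_2,
\]
and so $y^T\bm Qy=\|y\|_{L_2(\mu)}^2-8\|h\|_2^2\le2/L^2$.

Let $m=8n^2$, and substitute $y_i=\frac1m\sum_{j=1}^m\xi_{ij}$ with $\xi_{ij}\in\{\pm1\}$. The terms $\xi_{ij}^2$ of the resulting form have coefficients of total absolute value $\sum_i|\bm Q_{ii}|/m\le1/n$. Our program is this form with those terms deleted. On the whole cube $[-1,1]^{nm}$ it differs from $y^T\bm Qy$ by at most $1/n$. It is multilinear, so its maximum over the cube is attained at a sign vector. In a YES instance, setting $\xi_{ij}=f_i$ shows that the optimum is at least $1-1/n\ge3/4$. In a NO instance it is at most $2/L^2+1/n\le3/L^2$.
\end{proof}

\begin{theorem}\label{thm:qp}
There is a constant $c>0$ such that, assuming $\assume$, Boolean quadratic programming with $n$ variables has no polynomial time $c\ln n$-approximation. For every $\eps>0$, approximating it within $(\ln n)^{1-\eps}$ is NP-hard.
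\end{theorem}

\begin{proof}
Lemma~\ref{lem:qp} gives a gap of $L^2/4$, and it changes $\ln n$ by only a constant factor. Theorem~\ref{thm:framework} with $\eps=1/4$ and $p=\infty$ allows $L^2=\ln n$ for large $n$. Theorem~\ref{thm:np-gap} allows $L^2=(\ln n)^{1-\eps/2}$ with a polynomial time reduction.
\end{proof}

\section{NP-Hardness of the Center Hyperplane Problem}\label{sec:np}

In this section we prove Theorem~\ref{thm:np}. The tensor power of Section~\ref{sec:framework} has slightly superpolynomial size, so we start instead from Label Cover with small soundness. Our tests will be short signed sums that nearly cancel on every valid local labeling. If a vector is almost uncorrelated with all these labelings, then sampling its coordinates produces such a sum that does not cancel on the vector. The sampling is an instance of Maurey's empirical method~\cite{Pis81}.

\begin{defn}[Label Cover]
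An instance consists of a bipartite multigraph $(U,V,E)$ without isolated vertices, alphabets $\Sigma_U$ and $\Sigma_V$, and a map $\pi_e:\Sigma_U\to\Sigma_V$ for each edge $e=(u_e,v_e)$. A labeling satisfies $e$ if $\pi_e$ sends the label of $u_e$ to the label of $v_e$. The \emph{value} is the largest fraction of edges that a labeling can satisfy.
\end{defn}

\begin{theorem}[\cite{MR10}]\label{thm:mr}
There is a constant $C_2\ge1$ such that, for $1/\ln N\le\delta\le1/2$, SAT instances of size $N$ reduce to Label Cover instances with $\poly(N)$ edges and alphabets of size at most $\exp(\delta^{-C_2})$. The value is $1$ in the satisfiable case and at most $\delta$ otherwise. The reduction takes time polynomial in $N$ and the alphabet size.
\end{theorem}

\begin{theorem}[\cite{DS14}]\label{thm:ds}
If a Label Cover instance has value at most $\delta$, then its $t$-fold parallel repetition has value at most $(4\delta)^{t/4}$.
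\end{theorem}

Theorem~\ref{thm:np} follows from Lemma~\ref{lem:points} and the next result, applied with $\eps/2$.

\begin{theorem}\label{thm:np-gap}
For every $\eps\in(0,1/2)$ there is a deterministic polynomial time reduction from SAT to weighted subspaces of $\RR^n$, where $n\ge N$. It maps satisfiable formulas to YES instances, and unsatisfiable formulas to $(\infty,(\ln n)^{1/2-\eps})$-NO instances.
\end{theorem}

\begin{proof}
Let $\beta=\eps/3$. Apply Theorem~\ref{thm:mr} with soundness $(\ln N)^{-\beta/(2C_2)}$, and repeat the instance $\lceil48C_2/\beta\rceil$ times in parallel. Add unused labels so that $\Sigma_V=\FF_2^m$, with $m$ as small as possible. By Theorem~\ref{thm:ds}, for large $N$ we obtain in polynomial time an instance with soundness $\delta$ and alphabets of size at most $R$, where
\[
\delta=(\ln N)^{-5},\qquad\ln R\le(\ln N)^\beta.
\]
Set
\[
L=\lceil(\ln N)^{1/2-2\beta}\rceil,\qquad\ell=\lceil\ln(10RL)\rceil,\qquad s=64L^2\ell,\qquad\lambda=\frac{s}{2L}=32L\ell.
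\]
For large $N$, these parameters satisfy
\begin{align}\label{eq:params}
8\delta L^6\le1/s,\qquad\sqrt s+\sqrt{2s\ell}\le\lambda,\qquad(2R^2+2)^s\le N.
\end{align}

\emph{The space.} For $a,b\in\FF_2^m$ let $\chi_a(b)=(-1)^{a\cdot b}$. We consider functions $f:V\times\FF_2^m\to\RR$ with the norm $\|f\|^2=\EE_{e,a}f(v_e,a)^2$, where $e$ and $a$ are uniform. For $u\in U$, let $\Omega_u$ be the set of pairs $(e,a)$ with $u_e=u$. Inner products and norms on $\Omega_u$ refer to the uniform distribution. Define functions on $\Omega_u$ by
\[
f^u(e,a)=f(v_e,a),\qquad\phi_{u,\sigma}(e,a)=\chi_a(\pi_e(\sigma))\quad(\sigma\in\Sigma_U).
\]
Let $H_u$ be the span of the functions $\phi_{u,\sigma}$. Let $X$ be the space of all $f$ such that $f^u\in H_u$ for every $u$.

The Gram matrix of the $\phi_{u,\sigma}$ is the average, over $\omega\in\Omega_u$, of the matrices $(\phi_{u,\sigma}(\omega)\phi_{u,\sigma'}(\omega))_{\sigma,\sigma'}$. By Carath\'eodory's theorem, there is a distribution $\nu_u$ on at most $R^2+1$ points of $\Omega_u$ with the same average. Linear programming finds it in polynomial time. Thus
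\begin{align}\label{eq:nu}
\EE_{\nu_u}[gg']=\langle g,g'\rangle\qquad\text{for all }g,g'\in H_u.
\end{align}

\emph{The tests.} Call a sequence of points $\omega_1,\dots,\omega_s$ in the support of $\nu_u$, together with signs $\xi_1,\dots,\xi_s$, \emph{balanced} if
\[
\Big|\sum_{i=1}^s\xi_i\phi_{u,\sigma}(\omega_i)\Big|\le\lambda\qquad\text{for every }\sigma\in\Sigma_U.
\]
We use two kinds of linear functionals on $X$:
\begin{enumerate}
\item the coordinate $f(v,a)$, for each $v$ and $a$;
\item the sum $\lambda^{-1}\sum_i\xi_if^u(\omega_i)$, for each $u$ and each balanced sequence.
\end{enumerate}
By~\eqref{eq:params}, all tests can be listed in polynomial time. Repeating tests of the second kind or adding zero tests if necessary, we may assume that their number $n$ satisfies $N\le n\le\poly(N)$. Let $W\subseteq\RR^n$ be the image of $X$ under the tests. Let $\mu$ choose the coordinate test $(v_e,a)$ for uniform $e$ and $a$. Then the image of $f$ has $L_2(\mu)$ norm $\|f\|$.

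\emph{The satisfiable case.} Let the labels $\sigma_u$ and $b_v$ satisfy all edges, and put $f(v,a)=\chi_a(b_v)$. Then $f^u=\phi_{u,\sigma_u}$ for every $u$. So $f\in X$, $\|f\|=1$, and every test has absolute value at most $1$.

\emph{The unsatisfiable case.} Suppose, for a contradiction, that some $f\in X$ has $\|f\|=1$ and that all its tests have absolute value at most $L$. In particular, $|f|\le L$ everywhere.

We first find a vertex $u$ at which $f$ is almost uncorrelated with all labels. Let $\widehat f_v(b)=\EE_af(v,a)\chi_a(b)$. By Parseval's identity, $\sum_b\widehat f_v(b)^2\le L^2$. Put
\[
c_u=\max_\sigma|\langle f^u,\phi_{u,\sigma}\rangle|=\max_\sigma\big|\EE_{e:\,u_e=u}\,\widehat f_{v_e}(\pi_e(\sigma))\big|.
\]
Label each $u$ by a maximizing $\sigma$. Label each $v$ at random, choosing $b$ with probability at least $\widehat f_v(b)^2/L^2$. By Jensen's inequality, the expected fraction of satisfied edges is at least $\EE_uc_u^2/L^2$, where $u$ is the endpoint of a uniform edge. Hence $\EE_uc_u^2\le\delta L^2$. Since $\EE_u\|f^u\|^2=1$, some $u$ satisfies $\|f^u\|^2-c_u^2/(2\delta L^2)\ge1/2$. For this $u$,
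\[
\|f^u\|^2\ge1/2,\qquad c_u^2\le2\delta L^2\|f^u\|^2\le2\delta L^4.
\]

Let $\kappa=\EE_{\nu_u}|f^u|$. By~\eqref{eq:nu} and $|f^u|\le L$, we have $1/(2L)\le\kappa\le\|f^u\|$. Draw $\omega_1,\dots,\omega_s$ independently, choosing $\omega$ with probability $\nu_u(\omega)|f^u(\omega)|/\kappa$. Let $\xi_i$ be the sign of $f^u(\omega_i)$. By~\eqref{eq:nu} and~\eqref{eq:params}, for every $\sigma$,
\[
\big|\EE\,\xi_i\phi_{u,\sigma}(\omega_i)\big|\le\frac{c_u}{\kappa}\le\sqrt{8\delta}\,L^3\le\frac1{\sqrt s},
\qquad\text{while}\qquad
\EE\,\xi_if^u(\omega_i)=\frac{\|f^u\|^2}{\kappa}\ge\frac1{\sqrt2}.
\]
By Hoeffding's inequality, $\sum_i\xi_i\phi_{u,\sigma}(\omega_i)$ deviates from its mean by more than $\sqrt{2s\ell}$ with probability at most $2e^{-\ell}$. By~\eqref{eq:params} and a union bound, the sequence is unbalanced with probability at most $2Re^{-\ell}\le1/(5L)$.

The sum $S=\sum_i\xi_if^u(\omega_i)$ always lies in $[0,sL]$. Therefore
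\[
\EE\big[S\cdot\mathbf 1_{\text{balanced}}\big]\ge\frac{s}{\sqrt2}-\frac s5>\frac s2=\lambda L.
\]
So some balanced sequence gives a test of value greater than $L$, a contradiction. Thus $(W,\mu)$ is an $(\infty,L)$-NO instance. Since $\ln n=O(\ln N)$ and $2\beta<\eps$, we have $L\ge(\ln n)^{1/2-\eps}$ for large $N$.
\end{proof}

We leave open whether the sharp threshold $\sqrt{2\ln n}$ already follows from $\mathrm P\ne\mathrm{NP}$.

\end{document}
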